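\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,times,amssymb,amsmath,natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\QED}{~~\rule[-1pt]{6pt}{6pt}}
\renewenvironment{proof}{\textbf{Proof.}}{\QED\bigskip}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\idm}{\mathbf{I}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\E}{\mathop{\bf E}\nolimits}
\newcommand{\Prob}{\mathop{\bf Prob}\nolimits}
\newcommand{\Card}{\mathop{\bf Card}}
\newcommand{\Tr}{\mathop{\bf Tr}}
\newcommand{\Var}{\mathop{\bf Var}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lambdamax}{\lambda_{\rm max}}

\begin{document}
\title{Exact Detection Thresholds for Sparse Principal Component Analysis}
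\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the exact minimax threshold for detecting a sparse principal component in Gaussian data, when dimension, sample size and cardinality grow proportionally. Above this threshold, a single test has exponentially small error against every sparse component. Below it, a least favorable sparse component is indistinguishable from a uniformly random one. This gives the exact minimax error, which is attained using the eigenvalues of the sample covariance matrix alone. The same threshold governs estimation.
\end{abstract}
\maketitle

We consider the problem of deciding, from $m$ independent samples in $\reals^n$, between the hypotheses
\[
\mathcal{H}_0:~x\sim\cN(0,\idm_n)
\qquad\mbox{and}\qquad
\mathcal{H}_1:~x\sim\cN(0,\idm_n+\theta vv^T),
\]
where $v$ is an arbitrary unit vector with at most $k$ nonzero coefficients. As in \citep{dAsp12}, we work in the proportional regime $n/m\to\mu$, $k/n\to\kappa$. The largest eigenvalue of the sample covariance matrix detects the signal when $\theta>\sqrt{\mu}$ \citep{Baik05,Baik06}. Minimax rates are known up to constant factors \citep{Bert13,Cai15}, and \citet{dAsp12} asked how close tractable statistics come to them. In the proportional regime all these thresholds are constants. Rates therefore cannot say whether sparsity helps at a given $(\mu,\kappa)$, or whether a given test is optimal.

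Here, we locate the phase transition exactly. For a law $\pi$ on $\reals$, let $D_\pi(r)$ be the Kullback--Leibler divergence of $\sqrt{r}X+Z$ from $Z$, where $X\sim\pi$ and $Z\sim\cN(0,1)$ are independent. Let $\theta^*(\mu,\kappa)$ be the supremum of those $\theta$ for which some $\pi$ with $\E X^2=1$ and $\Prob(X\neq0)\le\kappa$ satisfies
\[
\mu\, D_\pi\!\left(\frac{\theta s}{\mu}\right)\le-\frac{s+\log(1-s)}{2},\quad\mbox{for all }s\in[0,1).
\]
Theorem~\ref{th:main} shows that the minimax sum of the two error probabilities is exponentially small when $\theta>\theta^*$. When $\theta<\theta^*$ it converges to
\[
2\,\Phi\left(-\sqrt{-\tfrac18\log(1-\theta^2/\mu)}\right),
\]
where $\Phi$ is the Gaussian distribution function. This is also the optimal error when nothing is known about $v$, so sparsity is worth nothing below the threshold. We further show that there is a critical density $\kappa_c(\mu)\in(0,1/3]$. For $\kappa>\kappa_c$ tractable eigenvalue tests are asymptotically minimax at every $\theta\neq\sqrt\mu$, and for $\kappa<\kappa_c$ they are not.

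Earlier sharp results concern Bayesian versions of the problem, where $v$ has independent coefficients with a known law. The \emph{estimation} threshold was predicted by \citet{Lesi15} and established by \citet{Miol17}. Second moment arguments give lower bounds for \emph{detection} \citep{Bank18,Perr18}, which do not reach the estimation threshold in general. \citet{ElAl20} proved that the two thresholds coincide in the spiked Wigner model. For rectangular data, \citet{ElAl18} proved contiguity in part of the region where estimation is impossible, and conjectured it in the whole region. Corollary~\ref{cor:iid} proves this statement for the spiked covariance model with symmetric bounded priors. To our knowledge, the minimax threshold was not known at any point where it is smaller than $\sqrt\mu$.

The proof trades samples, one at a time, for observations of $v$ in white noise. In one direction this works for every prior, and so produces a minimax test. In the other it is a discrete form of the adaptive interpolation of \citet{Barb19}, and is related to the Hamilton--Jacobi approach of \citet{Chen22}. It shows that the divergence between the hypotheses is $o(n)$ below the threshold. The main new step improves this bound to convergence in total variation. It uses held out samples to turn an estimator into a test, a familiar device (see e.g.\ \citealp{Ding25}), and shows that posterior overlaps have exponentially small tails. A second moment computation then only involves small overlaps. For efficient algorithms in the Wigner model, a relation between weak and strong testing was recently obtained by \citet{Nagd26}.

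Section~\ref{s:models} sets up the two observation models and Section~\ref{s:bounds} compares their divergences. Section~\ref{s:scalar} studies the scalar problem defining $\theta^*$. Section~\ref{s:detect} proves the main theorem. Section~\ref{s:tract} returns to tractable statistics, including the semidefinite relaxation used in \citep{dAsp12}.

\section{Gaussian models}\label{s:models}
Let $\cV_k$ be the set of unit vectors $v\in\reals^n$ with $\Card(v)\le k$. We write $P_v$ for the law of the $m$ samples under $\mathcal{H}_1$ and $P_0$ for their law under $\mathcal{H}_0$. The minimax error is
\[
\mathcal{E}_n\triangleq\inf_T\Big\{P_0(T=1)+\sup_{v\in\cV_k}P_v(T=0)\Big\},
\]
where $T$ ranges over randomized tests. Throughout, $\theta>0$ is fixed, $n/m\to\mu\in(0,\infty)$ and $k/n\to\kappa\in(0,1]$. The letters $c,C$ denote positive constants which do not depend on $n$. We use the convex functions
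\[
d(t)\triangleq\frac{t-\log(1+t)}{2}\qquad\mbox{and}\qquad h(s)\triangleq-\frac{s+\log(1-s)}{2}
\]
for $t\ge0$ and $s\in[0,1)$. They satisfy $h(s)\ge s^2/4$ and
\begin{equation}\label{eq:dual}
d(t)\ge st/2-h(s),\quad\mbox{with equality when }s=t/(1+t).
\end{equation}
Because Gaussians maximize entropy, a real random variable with second moment at least $1+t$ has divergence at least $d(t)$ from $\cN(0,1)$.

\subsection{Samples and white noise}
Let $\nu$ be a prior on the unit sphere and $P_\nu=\int P_v\,d\nu(v)$. We draw $v\sim\nu$ and consider the two kinds of observations
\[
x_i=\sqrt\theta\,g_iv+z_i,\quad i\ge1,\qquad\mbox{and}\qquad Y_r=rv+B_r,\quad r\ge0.
\]
Here $g_i\sim\cN(0,1)$, $z_i\sim\cN(0,\idm_n)$ and the Brownian motion $B$ in $\reals^n$ are independent of each other and of $v$. Let $\cF_{j,r}$ be generated by $x_1,\ldots,x_j$ and $(Y_u)_{u\le r}$. The likelihood ratio on $\cF_{j,r}$, with respect to the model without signal, is
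\[
L(j,r)=\int e^{Y_r^Tw-r/2}\prod_{i=1}^j\ell_w(x_i)\,d\nu(w),
\qquad
\ell_w(x)=\frac{1}{\sqrt{1+\theta}}\exp\left(\frac{\theta(w^Tx)^2}{2(1+\theta)}\right).
\]
We set
\[
F(j,r)=\E\log L(j,r),\qquad b(j,r)=\E[v\,|\,\cF_{j,r}],\qquad q(j,r)=\E\|b(j,r)\|_2^2 .
\]
Thus $F(m,0)=\KL(P_\nu\|P_0)$, while $F(0,r)$ is the divergence of $\sqrt r\,v+z$ from $z\sim\cN(0,\idm_n)$.

It\^o's formula and the innovation theorem show that, for $r\le r'$,
\begin{equation}\label{eq:ito}
\log L(j,r')-\log L(j,r)=\int_r^{r'}b(j,u)^Td\tilde B_u+\frac12\int_r^{r'}\|b(j,u)\|_2^2\,du,
\end{equation}
where $\tilde B$ is a Brownian motion. Taking expectations gives $\partial_rF=q/2$, the identity of \citet{Guo05}. Since $b(j,\cdot)$ is a martingale,
\begin{equation}\label{eq:mart}
\E\|b(j,r')-b(j,r)\|_2^2=q(j,r')-q(j,r).
\end{equation}
In particular $q(j,\cdot)$ is nondecreasing with values in $[0,1]$. In the other variable, the chain rule gives
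\begin{equation}\label{eq:chain}
F(j+1,r)-F(j,r)=\E\,\KL\big(\mbox{law of $x_{j+1}$ given $\cF_{j,r}$}~\|~\cN(0,\idm_n)\big).
\end{equation}

We call $\nu$ \emph{homogeneous} if it is the uniform law on the orbit of a unit vector under a compact group of orthogonal matrices. In that case the law of $L(j,r)$ given $v$ does not depend on $v$.

\subsection{Concentration}
We write $\E_v$ and $\Prob_v$ when the signal is a fixed unit vector $v$, which need not lie in the support of $\nu$.

\begin{lemma}\label{lem:conc}
Suppose $j,r=O(n)$ and let $f=\log L(j,r)$. Uniformly in $\nu$ and $v$, we have $\E_v|f-\E_vf|\le C\sqrt n$. For each $\eta>0$ there is $c>0$ such that $\Prob_v(|f-\E_vf|\ge\eta n)\le2e^{-cn}$.
\end{lemma}
\begin{proof}
Write the $j\times n$ data matrix as $W(\idm_n+\theta vv^T)^{1/2}$ and $Y_r=rv+\sqrt r\,z$, where $W$ and $z$ have independent standard Gaussian coefficients. As a function of $(W,z)$, the gradient of $f$ is a posterior average of gradients of the exponents in $L(j,r)$. Hence $\|\nabla f\|_2^2\le\theta^2\|W\|^2+r$, where $\|W\|$ is the spectral norm. The Maurey--Pisier inequality \citep{Pisi86} gives
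\[
\E_v\exp\big(\lambda(f-\E_vf)\big)\le\E\exp\big(2\lambda^2\|\nabla f\|_2^2\big).
\]
Since $\Prob(\|W\|\ge\sqrt j+\sqrt n+t)\le e^{-t^2/2}$ \citep{Davi01}, the right hand side is at most $e^{C\lambda^2n}$ when $|\lambda|\le1/C$. Both claims follow.
\end{proof}

\section{Divergence bounds}\label{s:bounds}
We now compare $F(m,0)$ with the divergences $F(0,r)$ of the white noise model. The lower bound requires no assumption on the prior.

\begin{proposition}\label{prop:lower}
For every prior $\nu$ and every $s\in[0,1)$, we have
\[
F(m,0)\ge F(0,\theta ms)-m\,h(s)-\frac{\theta\sqrt m}{2}.
\]
\end{proposition}
\begin{proof}
Given $\cF_{j,r}$, the projection of $x_{j+1}$ on the direction of $b=b(j,r)$ has second moment at least $1+\theta\|b\|_2^2$. So \eqref{eq:chain} and \eqref{eq:dual} yield
\[
F(j+1,r)-F(j,r)\ge\E\,d(\theta\|b\|_2^2)\ge\frac{\theta s}{2}\,q(j,r)-h(s).
\]
Let $\bar F(j,r)$ and $\bar q(j,r)$ be the averages of $F(j,\cdot)$ and $q(j,\cdot)$ over $[r,r+w]$. They satisfy the same inequality. Moreover $\partial_r\bar F=\bar q/2$ and $\bar q(j,\cdot)$ is $1/w$-Lipschitz, so
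\[
\bar F(j,r+\theta s)\le\bar F(j,r)+\frac{\theta s}{2}\,\bar q(j,r)+\frac{\theta^2}{4w}.
\]
Together these give $\bar F(j+1,r)\ge\bar F(j,r+\theta s)-h(s)-\theta^2/(4w)$. We iterate $m$ times, use $\bar F(m,0)\le F(m,0)+w/4$ and $\bar F(0,\cdot)\ge F(0,\cdot)$, and set $w=\theta\sqrt m$.
\end{proof}

For homogeneous priors this bound is tight to first order. The next lemma reverses its first inequality wherever $q(j,\cdot)$ is nearly constant.

\begin{lemma}\label{lem:step}
Let $\nu$ be homogeneous, $j,r=O(n)$ and $1\le w\le n$. Setting $q=q(j,r)$ and $\delta=q(j,r+w)-q(j,r)$, we have
\[
F(j+1,r)-F(j,r)\le d(\theta q)+C\left(\sqrt\delta+\frac{\sqrt n}{w}\right).
\]
\end{lemma}
\begin{proof}
Write $\cF=\cF_{j,r}$, $b=b(j,r)$ and $\beta=\|b\|_2^2$. We first show that $\beta$ is close to its mean $q$. By \eqref{eq:mart}, we have $\E\big|\|b(j,u)\|_2^2-\beta\big|\le2\sqrt\delta$ for $u\in[r,r+w]$. Then \eqref{eq:ito} gives
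\[
\E\big|\log L(j,r+w)-\log L(j,r)-w\beta/2\big|\le\sqrt w+w\sqrt\delta .
\]
By homogeneity and Lemma~\ref{lem:conc}, both logarithms are within $C\sqrt n$ of constants in $L^1$. Hence
\begin{equation}\label{eq:beta}
\E|\beta-q|\le4\sqrt\delta+C\sqrt n/w.
\end{equation}

Now let $x=\sqrt\theta\,gv+z$ be the next sample. In terms of mutual information, \eqref{eq:chain} reads
\begin{equation}\label{eq:info}
F(j+1,r)-F(j,r)=\frac\theta2-I(v;x\,|\,g,\cF)-I(g;x\,|\,\cF).
\end{equation}
Given $g$, observing $x$ is equivalent to observing $Y$ for an additional time $t=\theta g^2$. Using $\E[t\ones_{t>w}]\le3\theta^2/w$, we get
\[
I(v;x\,|\,g,\cF)=\frac12\,\E\int_0^t\big(1-q(j,r+u)\big)\,du\ge\frac\theta2(1-q-\delta)-\frac{3\theta^2}{2w}.
\]
For the last term of \eqref{eq:info}, let $e$ be an $\cF$-measurable unit vector with $e^Tb=\|b\|_2$, and let $\gamma=\Var(e^Tv\,|\,\cF)$. Given $\cF$, the best linear estimate of $g$ from $e^Tx$ has mean squared error $(1+\theta\gamma)/(1+\theta\beta+\theta\gamma)$. Since $g$ is Gaussian, this implies
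\[
I(g;x\,|\,\cF)\ge\frac12\,\E\log\frac{1+\theta\beta+\theta\gamma}{1+\theta\gamma}\ge\frac12\log(1+\theta q)-\frac\theta2\,\E|\beta-q|-\frac\theta2\,\E\gamma .
\]
The estimate $e^T(Y_{r+w}-Y_r)/w$ of $e^Tv$ has mean squared error $1/w$, so $\E\gamma\le\delta+1/w$ by \eqref{eq:mart}. Substituting these bounds and \eqref{eq:beta} in \eqref{eq:info} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:upper}
If $\nu$ is homogeneous and $m=O(n)$, we have
\[
F(m,0)\le\sup_{s\in[0,1)}\big\{F(0,\theta ms)-m\,h(s)\big\}+Cn^{7/8}.
\]
\end{proposition}
\begin{proof}
Set $w=n^{5/8}$ and draw $r_m$ uniformly from $[0,n^{7/8}]$. For $j=m-1,\ldots,0$, define
\[
q_j=q(j,r_{j+1}),\qquad s_j=\frac{\theta q_j}{1+\theta q_j},\qquad r_j=r_{j+1}+\theta s_j,
\]
and $\delta_j=q(j,r_{j+1}+w)-q_j$. Since $q(j,\cdot)$ is nondecreasing, $F(j,r_j)\ge F(j,r_{j+1})+\theta s_jq_j/2$. Lemma~\ref{lem:step} and the equality case of \eqref{eq:dual} then give
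\[
F(j+1,r_{j+1})\le F(j,r_j)-h(s_j)+C\big(\sqrt{\delta_j}+n^{-1/8}\big).
\]
Let $\bar s$ be the average of the $s_j$, so that $r_0=r_m+\theta m\bar s$. Summing over $j$, and using the convexity of $h$ and $0\le\partial_rF\le1/2$, we obtain
\[
F(m,0)\le F(m,r_m)\le F(0,\theta m\bar s)-m\,h(\bar s)+Cn^{7/8}+C\sum_{j=0}^{m-1}\sqrt{\delta_j}.
\]
Each map $r_{j+1}\mapsto r_j$ is the identity plus a nondecreasing function. So each $r_j$ has a density bounded by $n^{-7/8}$, and
\[
\E\,\delta_j\le n^{-7/8}\int_0^\infty\big(q(j,r+w)-q(j,r)\big)\,dr\le n^{-7/8}w=n^{-1/4}.
\]
Averaging over $r_m$ finishes the proof.
\end{proof}

\section{The scalar problem}\label{s:scalar}
For a law $\pi$ with finite second moment, let $X\sim\pi$, $Y=\sqrt rX+Z$, and recall that $D_\pi(r)$ is the divergence of $Y$ from $\cN(0,1)$. It is convex in $\pi$. By \citep{Guo05,Guo11},
\begin{equation}\label{eq:scalar}
D_\pi(r)=\frac r2\E X^2-I(X;Y),\qquad
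D_\pi'(r)=\frac12\E\big[\E[X|Y]^2\big],\qquad
D_\pi''(r)=\frac12\E\big[\Var(X|Y)^2\big].
\end{equation}
We say that a law $\pi$ with $\E X^2=1$ is \emph{admissible at $\theta$} if
\begin{equation}\label{eq:adm}
\mu\,D_\pi(\theta s/\mu)\le h(s),\quad\mbox{for all }s\in[0,1).
\end{equation}
It is then admissible at every smaller value. Since $D_\pi(r)\ge d(r)\sim r^2/4$ and $h(s)\sim s^2/4$ near zero, admissibility forces $\theta\le\sqrt\mu$. Let $\cP_\kappa$ be the set of laws with $\E X^2=1$ and $\Prob(X\ne0)\le\kappa$, and define
\begin{equation}\label{eq:star}
\theta^*(\mu,\kappa)\triangleq\sup\{\theta:~\mbox{some $\pi\in\cP_\kappa$ is admissible at $\theta$}\}.
\end{equation}
For fixed $\theta$, this is a convex feasibility problem in $\pi$. Our first lemma shows that bounded laws suffice below the threshold.

\begin{lemma}\label{lem:trunc}
If $\theta<\theta^*$, there is a symmetric law in $\cP_\kappa$ with bounded support which is admissible at some $\theta_1>\theta$.
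\end{lemma}
\begin{proof}
Take $\pi\in\cP_\kappa$ admissible at $\theta_2>\theta$. By convexity we can assume that $\pi$ is symmetric. Then $2D_\pi'(r)=\E[N(Z)^2/\ell(Z)]$, where
\[
\ell(y)=\int\cosh(\sqrt rxy)\,e^{-rx^2/2}d\pi(x),\qquad N(y)=\int x\sinh(\sqrt rxy)\,e^{-rx^2/2}d\pi(x).
\]
Let $\ell_M,N_M$ be the same integrals restricted to $|x|\le M$, for $M$ large. For $y>0$, the ratio $N/\ell$ is a weighted average of $x\tanh(\sqrt rxy)$, which increases with $|x|$. Hence $0\le N_M/\ell_M\le N/\ell$. Since also $\ell_M\le\ell$, we get $N_M^2/\ell_M\le N^2/\ell$, and by symmetry this holds for all $y$.

Let $\pi_M$ be the law of $X\ones_{|X|\le M}$. Its two integrals are $\ell_M+\Prob(|X|>M)$ and $N_M$. So $D_{\pi_M}'\le D_\pi'$, hence $D_{\pi_M}\le D_\pi$. If $c_M$ is the variance of $\pi_M$, rescaling $\pi_M$ to unit variance gives a law in $\cP_\kappa$ which is admissible at $c_M\theta_2$. Finally, $c_M\to1$ as $M\to\infty$.
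\end{proof}

Above the threshold, condition \eqref{eq:adm} fails with a uniform margin.

\begin{lemma}\label{lem:margin}
Suppose $\theta>\theta^*$ and set $\mu_n=n/m$. There is $c>0$ such that, for $n$ large and every $\pi\in\cP_{k/n}$,
\[
\sup_{s\in[0,1)}\big\{\mu_nD_\pi(\theta s/\mu_n)-h(s)\big\}\ge c.
\]
\end{lemma}
\begin{proof}
Otherwise the supremum tends to zero along a subsequence of laws $\pi_n$. We can assume that $\pi_n$ converges weakly to a law $\pi$, which satisfies $\Prob(X\neq0)\le\kappa$ and $\alpha\triangleq\E X^2\le1$. Fix $s$, and let $r_n=\theta s/\mu_n$ and $r=\theta s/\mu$. By lower semicontinuity of the divergence, $\pi$ satisfies \eqref{eq:adm}. It remains to show that $\alpha=1$, which contradicts $\theta>\theta^*$.

Let $Y_n=\sqrt{r_n}X_n+Z$ with $X_n\sim\pi_n$, and $f(y)=\frac14y^2\ones_{|y|>T}$. The Donsker--Varadhan inequality gives $D_{\pi_n}(r_n)\ge\E f(Y_n)-\log\E e^{f(Z)}$. We have $\E Y_n^2\to1+r$ and $\lim_n\E[Y_n^2\ones_{|Y_n|\le T}]\le1+r\alpha$. Letting $n\to\infty$ and then $T\to\infty$, we get $\liminf_nD_{\pi_n}(r_n)\ge r(1-\alpha)/4$. So $\theta s(1-\alpha)/4\le h(s)$ for all $s$, and $s\to0$ gives $\alpha=1$.
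\end{proof}

The next bounds compare $\theta^*$ with the eigenvalue threshold $\sqrt\mu$.

\begin{proposition}\label{prop:explicit}
The threshold $\theta^*(\mu,\kappa)$ is nondecreasing in $\kappa$ and satisfies
\[
\min(1,3\kappa)\sqrt\mu\le\theta^*(\mu,\kappa)\le\sqrt\mu .
\]
For fixed $\mu$, we have $\theta^*(\mu,\kappa)\le(2+o(1))\sqrt{\mu\kappa\log(1/\kappa)}$ as $\kappa\to0$.
\end{proposition}
\begin{proof}
Monotonicity and the bound $\sqrt\mu$ follow from the definition and the remark preceding it. For the lower bound we can assume $\kappa\le1/3$. Let $X=\pm\kappa^{-1/2}$ with probability $\kappa/2$ each, and $X=0$ otherwise. The posterior probabilities $p_+,p_-,p_0$ of these three values satisfy $p_+p_-/p_0^2\le\kappa^2/(4(1-\kappa)^2)\le1/16$. Therefore
\[
\kappa\Var(X|Y)=(1-p_0)p_0+4p_+p_-\le p_0-\tfrac34p_0^2\le\tfrac13 .
\]
By \eqref{eq:scalar}, $D_\pi(r)\le r^2/(36\kappa^2)$. Since $h(s)\ge s^2/4$, this law is admissible at $3\kappa\sqrt\mu$.

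For the last claim, let $\pi\in\cP_\kappa$ be admissible at $\theta$, with $\kappa\le1/2$. Conditioning on whether $X=0$ gives $I(X;Y)\le H(\kappa)+\frac\kappa2\log(1+r/\kappa)$, where $H$ is the binary entropy. Taking $s=\theta/(1+\theta)$ in \eqref{eq:adm} and using \eqref{eq:dual} and \eqref{eq:scalar}, we get
\[
d(\theta)\le\mu H(\kappa)+\frac{\mu\kappa}{2}\log\left(1+\frac{\theta^2}{\mu\kappa}\right).
\]
Since $\theta^2\le\mu$, this first shows that $\theta^2=O(\kappa\log(1/\kappa))$. The last term is then $o(H(\kappa))$, and $d(\theta)\sim\theta^2/4$ gives the claim.
\end{proof}

\section{Detection problems}\label{s:detect}

\subsection{Above the threshold}
The test is the likelihood ratio of the prior which minimizes the divergence from $P_0$.

\begin{proposition}\label{prop:above}
Suppose $\theta>\theta^*$. For $n$ large, we have $\KL(P_\nu\|P_0)\ge cn$ for every prior $\nu$ on $\cV_k$, and $\mathcal{E}_n\le e^{-c'n}$ for some $c'>0$.
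\end{proposition}
\begin{proof}
Let $\pi$ be the law of $\sqrt n\,v_i$, where $v\sim\nu$ and $i$ is a uniformly random index. Then $\pi\in\cP_{k/n}$. The divergence from a product measure is at least the sum of the divergences of the marginals. By convexity, this gives $F(0,r)\ge nD_\pi(r/n)$. Proposition~\ref{prop:lower} and Lemma~\ref{lem:margin} now prove the first claim.

The set of mixtures $P_\nu$ is convex, and compact in total variation because $\cV_k$ is compact. Let $P^*$ minimize $\KL(\cdot\|P_0)$ over this set and let $L^*=dP^*/dP_0$. The projection inequality of \citet{Csis75} states that $\KL(P\|P_0)\ge\KL(P\|P^*)+\KL(P^*\|P_0)$ for every $P$ in the set. With $P=P_v$, it gives
\[
\E_v\log L^*\ge\KL(P^*\|P_0)\ge cn,\quad\mbox{for all }v\in\cV_k.
\]
We reject $\mathcal{H}_0$ when $\log L^*>cn/2$. The error under $P_0$ is at most $e^{-cn/2}$ by Markov's inequality. The error under $P_v$ is exponentially small, uniformly in $v$, by Lemma~\ref{lem:conc}.
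\end{proof}

\subsection{Below the threshold}
Let $\omega$ be the uniform law on the sphere. The likelihood ratio $L_\omega=dP_\omega/dP_0$ depends only on the eigenvalues of the sample covariance matrix. \citet{Onat13} proved that, for $\theta<\sqrt\mu$ and under $P_0$,
\begin{equation}\label{eq:omh}
\log L_\omega\xrightarrow{~\mathcal{L}~}\cN(-\sigma^2/2,\,\sigma^2),\qquad\sigma^2=-\tfrac12\log(1-\theta^2/\mu).
\end{equation}
We will show that a sparse prior can mimic $\omega$. In this subsection we make the following assumptions.
\begin{itemize}
\item[(i)] The law $\pi$ is symmetric, has bounded support, and is admissible at some $\theta_1>\theta$. In particular $\theta<\sqrt\mu$.
\item[(ii)] For each $n$ we are given $a\in\reals^n$ with $\|a\|_2^2=n$ and $\|a\|_\infty\le M$, for a constant $M$. The empirical law $\pi_n$ of the $2n$ numbers $\pm a_i$ converges weakly to $\pi$.
\item[(iii)] The prior $\nu$ is the law of a uniformly random signed permutation of $a/\sqrt n$. It is homogeneous.
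\end{itemize}
We fix $\tau>0$ with $(1+\tau)\theta<\theta_1$ and set $m'=\lceil(1+\tau)m\rceil$.

\begin{lemma}\label{lem:small}
We have $F(m',0)=o(n)$.
\end{lemma}
\begin{proof}
We first show that $F(0,nr)\le nD_\pi(r)+o(n)$, uniformly for bounded $r$. Round the coefficients of $a$ toward zero to multiples of $n^{-1/2}$. This gives $\tilde a$ with $\|a-\tilde a\|_2\le1$ and $\|\tilde a\|_2^2\le n$. Let $\tilde\pi$ be the empirical law of the numbers $\pm\tilde a_i$. The uniform law on signed permutations of $\tilde a$ is the product law $\tilde\pi^{\otimes n}$ conditioned on the histogram of absolute values. By the method of types, this histogram has probability at least $(n+1)^{-M\sqrt n-1}$. For $y=\sqrt r\,a+z$, we therefore have
\[
F(0,nr)\le\sqrt r\,\E\|y\|_2+\sum_{i=1}^n\E\log\tilde\ell(y_i)+O(\sqrt n\log n),
\qquad
\tilde\ell(t)=\int e^{\sqrt rxt-rx^2/2}d\tilde\pi(x).
\]
The first term is $O(\sqrt n)$. The function $\tilde\ell$ is even and is a density with respect to $\cN(0,1)$, so the sum is at most $nD_{\pi_n}(r)$ by Gibbs' inequality. By dominated convergence, $D_{\pi_n}\to D_\pi$ pointwise. The convergence is locally uniform since these functions are $1/2$-Lipschitz.

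For $n$ large we have $\theta m'/n\le\theta_1/\mu$ and $m'\ge n/\mu$. Admissibility then gives, uniformly in $s$,
\[
F(0,\theta m's)\le nD_\pi(\theta_1s/\mu)+o(n)\le m'h(s)+o(n),
\]
and we conclude by Proposition~\ref{prop:upper}.
\end{proof}

Let $R$ be the inner product of two independent draws from the posterior of $v$ given the first $m$ samples, and write $\langle\cdot\rangle$ for the average over these draws. The $m'-m$ remaining samples let us bound the tails of $R$.

\begin{lemma}\label{lem:overlap}
For each $\epsilon>0$ there is $c>0$ such that $\E\langle\ones_{|R|>\epsilon}\rangle\le e^{-cn}$ for $n$ large.
\end{lemma}
\begin{proof}
Draw $w$ from the posterior given the first $m$ samples. The pair $(v,w)$ is distributed as two posterior draws, so we must bound $p=\Prob(|v^Tw|>\epsilon)$. Consider the event
\[
A=\left\{\frac{1}{m'-m}\sum_{i=m+1}^{m'}(w^Tx_i)^2\ge1+\frac{\theta\epsilon^2}{2}\right\}.
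\]
Given $v$ and $w$, the sum is $1+\theta(v^Tw)^2$ times a $\chi^2$ variable with $m'-m$ degrees of freedom. So $\Prob(A)\ge p/2$ for $n$ large. If the same procedure is run on $m'$ samples from $\mathcal{H}_0$, the sum is exactly $\chi^2$, and $A$ has probability at most $e^{-c_1n}$ for some $c_1>0$. The likelihood ratio between the two experiments is $L(m',0)$, hence
\[
p/2\le\Prob\big(\log L(m',0)>c_1n/2\big)+e^{c_1n/2}e^{-c_1n}.
\]
By homogeneity and Lemma~\ref{lem:small}, $\E_v\log L(m',0)=o(n)$ on the support of $\nu$. The first term is therefore exponentially small by Lemma~\ref{lem:conc}.
\end{proof}

\begin{proposition}\label{prop:below}
Under assumptions {\rm(i)--(iii)}, the total variation distance between $P_\nu$ and $P_\omega$ tends to zero.
\end{proposition}
\begin{proof}
Write $L=L(m,0)$, $L_v=dP_v/dP_0$, and $\E_0$ for expectation under $P_0$. A Gaussian integral gives $\E_0L_vL_w=(1-\theta^2(v^Tw)^2)^{-m/2}$ whenever $\theta|v^Tw|<1$. For $\epsilon<1/\theta$, the contribution of small overlaps to $\E_0L^2$ is thus
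\[
S_\epsilon\triangleq\E\left[\ones_{|Q|\le\epsilon}\,(1-\theta^2Q^2)^{-m/2}\right],
\]
where $Q$ is the inner product of two independent draws from the prior $\nu$.

We first bound $S_\epsilon$. Fix $\eta>0$ with $(1+\eta)^2\theta^2<\mu$ and set $\lambda=(1+\eta)\theta^2/\mu$. For $\epsilon$ small and $n$ large, $(1-\theta^2Q^2)^{-m/2}\le e^{\lambda nQ^2/2}$ when $|Q|\le\epsilon$. We can write $Q=n^{-1}\sum_i\pm a_ia_{\varsigma(i)}$, with independent uniform signs and a uniform permutation $\varsigma$. Given $\varsigma$, the variable $\sqrt nQ$ is subgaussian with variance parameter $V=n^{-1}\sum_ia_i^2a_{\varsigma(i)}^2$. It follows that
\[
\E\big[e^{\lambda nQ^2/2}\,|\,\varsigma\big]\le(1-\lambda V)^{-1/2},\quad\mbox{when }\lambda V<1.
\]
We have $\E V=1$, and a transposition changes $V$ by at most $2M^4/n$. Concentration on the symmetric group \citep{Maur79} gives $\Prob(V>1+\eta)\le e^{-c_2n}$, where $c_2$ depends only on $\eta$ and $M$. Choosing $\epsilon$ so that also $\lambda\epsilon^2<c_2$, we obtain
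\begin{equation}\label{eq:second}
\limsup_nS_\epsilon\le K_\eta\triangleq\big(1-(1+\eta)^2\theta^2/\mu\big)^{-1/2}.
\end{equation}

We now discard large overlaps. With $c$ given by Lemma~\ref{lem:overlap} for this $\epsilon$, let
\[
G=\left\{L\le e^{cn/8}~\mbox{ and }~\langle\ones_{|R|>\epsilon}\rangle\le e^{-cn/2}\right\}.
\]
Since $F(m,0)\le F(m',0)=o(n)$, Lemmas~\ref{lem:conc} and~\ref{lem:overlap} show that $P_\nu(G)\to1$. Splitting $L^2=\iint L_vL_w\,d\nu\,d\nu$ according to the size of $|v^Tw|$ gives
\begin{equation}\label{eq:trunc}
\E_0[L^2\ones_G]\le S_\epsilon+\E_0\big[L^2\langle\ones_{|R|>\epsilon}\rangle\ones_G\big]\le S_\epsilon+e^{-cn/4}.
\end{equation}

It remains to compare $L$ with $L_\omega$. Let $\Lambda$ be the lognormal limit of $L_\omega$ in \eqref{eq:omh}, so that $\E\Lambda=1$ and $\E\Lambda^2=e^{\sigma^2}=K_0$. For $J>0$, set $f=\min(L_\omega,J)$ and $\Lambda_J=\min(\Lambda,J)$. Since $f$ is invariant under rotations of $\reals^n$, it has the same mean under $P_\nu$ and $P_\omega$. Therefore
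\[
\E_0[L\ones_Gf]\ge\E_0[L_\omega f]-J\,P_\nu(G^c),
\]
and the lower limit of the right hand side is at least $\E[\Lambda\Lambda_J]$. Together with \eqref{eq:second} and \eqref{eq:trunc}, this yields
\[
\limsup_n\E_0(L\ones_G-f)^2\le K_\eta-2\E[\Lambda\Lambda_J]+\E\Lambda_J^2=K_\eta-K_0+\E(\Lambda-\Lambda_J)^2 .
\]
Finally,
\[
\E_0|L-L_\omega|\le P_\nu(G^c)+\big(\E_0(L\ones_G-f)^2\big)^{1/2}+(1-\E_0f),
\]
and $\E_0f\to\E\Lambda_J$. Letting $\eta\to0$ and $J\to\infty$ shows that $\E_0|L-L_\omega|\to0$.
\end{proof}

\subsection{The minimax threshold}
We can now state the main result. An estimator is a randomized function $\hat v$ of the samples with values in the unit sphere.

\begin{theorem}\label{th:main}
Suppose $n/m\to\mu\in(0,\infty)$ and $k/n\to\kappa\in(0,1]$, and let $\theta^*=\theta^*(\mu,\kappa)$ be defined by \eqref{eq:star}.
\begin{enumerate}
\item If $\theta>\theta^*$, there is $c>0$ such that, for $n$ large, $\mathcal{E}_n\le e^{-cn}$ and some estimator satisfies $\E_v(\hat v^Tv)^2\ge c$ for all $v\in\cV_k$.
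\item If $0<\theta<\theta^*$, then
\[
\mathcal{E}_n\longrightarrow2\,\Phi(-\sigma/2),\qquad\sigma^2=-\tfrac12\log(1-\theta^2/\mu),
\]
and this limit is attained by the test $\ones_{\{L_\omega>1\}}$. Moreover, every sequence of estimators satisfies $\inf_{v\in\cV_k}\E_v(\hat v^Tv)^2\to0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose $\theta<\theta^*$ and take $\pi$ from Lemma~\ref{lem:trunc}. Form a vector from $n$ equally spaced quantiles of $\pi$, set $o(n)$ further coefficients to zero so that at most $k$ remain, and rescale. This gives a vector $a$ satisfying (ii), and the prior $\nu$ is supported on $\cV_k$. By Proposition~\ref{prop:below} and \eqref{eq:omh},
\[
\mathcal{E}_n\ge\E_0\min(L,1)=\E_0\min(L_\omega,1)+o(1)\longrightarrow2\,\Phi(-\sigma/2).
\]
The test $\ones_{\{L_\omega>1\}}$ is rotation invariant, so its error is $\E_0\min(L_\omega,1)$ for every $v$. For estimation, let $\Gamma_j=\E[vv^T|\cF_{j,0}]$. We have $\E(\hat v^Tv)^2\le\E\|\Gamma_m\|_F\le(\E\langle R^2\rangle)^{1/2}$, which tends to zero by Lemma~\ref{lem:overlap}.

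Now suppose $\theta>\theta^*$. The bound on $\mathcal{E}_n$ is Proposition~\ref{prop:above}. For estimation, let $\nu$ be any prior on $\cV_k$, which we can take symmetric since $P_v=P_{-v}$. By Proposition~\ref{prop:above}, there is $j<m$ for which the increment \eqref{eq:chain} at $r=0$ is at least a constant $c_3>0$. To bound this increment from above, we condition on $g=g_{j+1}$ and use $\KL\le\log(1+\chi^2)$. With $R$ now the posterior overlap after $j$ samples, this gives
\[
c_3\le\E\log\langle\cosh(\theta g^2R)\rangle\le\E\log\big(1+\cosh(\theta g^2)\,\E\|\Gamma_j\|_F^2\big).
\]
Here we used $\cosh(tR)\le1+R^2\cosh t$, the identity $\langle R^2\rangle=\|\Gamma_j\|_F^2$, and Jensen's inequality. By dominated convergence, $\E\|\Gamma_j\|_F^2\ge c_4$ for a constant $c_4>0$ which does not depend on $\nu$. Since $\Gamma_j$ is a martingale with unit trace, the leading eigenvector $\hat v$ of $\Gamma_m$ satisfies
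\[
\E(\hat v^Tv)^2=\E\lambdamax(\Gamma_m)\ge\E\|\Gamma_m\|_F^2\ge c_4 .
\]
For fixed $n$, the map $v\mapsto\E_v(\hat v^Tv)^2$ is continuous, uniformly over estimators. The minimax theorem applied to a fine finite net of $\cV_k$ then gives one estimator achieving $c_4/2$ for all $v\in\cV_k$.
\end{proof}

The same argument applies to the Bayesian problem. The largest $\theta$ at which $\pi$ is admissible is the estimation threshold given by the formula of \citet{Miol17}.

\begin{corollary}\label{cor:iid}
Let $\pi$ satisfy {\rm(i)} and let $\nu$ be the law of $\xi/\|\xi\|_2$, where $\xi\sim\pi^{\otimes n}$ is conditioned to be nonzero. Then $P_\nu$ and $P_0$ are mutually contiguous, and $\log(dP_\nu/dP_0)$ has the limit \eqref{eq:omh} under $P_0$.
\end{corollary}
\begin{proof}
Given the histogram of the $|\xi_i|$, the prior has the form (iii). By the law of large numbers, (ii) holds almost surely. Proposition~\ref{prop:below} and the convexity of total variation show that $\E_0|dP_\nu/dP_0-L_\omega|\to0$. Contiguity follows from \eqref{eq:omh} and Le Cam's first lemma.
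\end{proof}

\section{Tractable statistics}\label{s:tract}

\subsection{Eigenvalue tests}
For $\theta<\sqrt\mu$, \citet{Onat13} show that $\log L_\omega$ agrees, up to $o(1)$ in probability, with an affine function of $\sum_i\log(z_0-\lambda_i)$. Here the $\lambda_i$ are the eigenvalues of the sample covariance matrix $\hat\Sigma$ and $z_0=(1+\theta)(n/m+\theta)/\theta$. The minimax error in part (2) of Theorem~\ref{th:main} is therefore attained in polynomial time.

By Proposition~\ref{prop:explicit}, the critical density
\[
\kappa_c(\mu)\triangleq\inf\{\kappa:~\theta^*(\mu,\kappa)=\sqrt\mu\}
\]
lies in $(0,1/3]$. When $\kappa>\kappa_c$, the statistic above is asymptotically minimax for $\theta<\sqrt\mu$, and $\lambdamax(\hat\Sigma)$ has vanishing error for $\theta>\sqrt\mu$. When $\kappa<\kappa_c$, there is a window $\theta^*<\theta<\sqrt\mu$ where the minimax error is exponentially small, while every eigenvalue test has limiting error at least $2\Phi(-\sigma/2)$.

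\subsection{The semidefinite relaxation}
Write $\hat\Sigma=A^TA$, where $A$ has columns $a_1,\ldots,a_n$. The statistic of \citet{dAsp08,dAsp12} is
\[
\psi(\rho)=\max_{X\succeq0,~\Tr X=1}~\sum_{i=1}^n\Tr\big(X^{1/2}(a_ia_i^T-\rho\idm)X^{1/2}\big)_+,
\]
and it is used in \citep{dAsp12} with $\rho$ of order $1/n$. It was suggested there that $\psi(\rho)$ improves on $\lambdamax(\hat\Sigma)$ when $\kappa$ and $\mu$ are small. To first order, this is not the case.

\begin{proposition}
If $\rho\to0$ and $\theta\le\sqrt\mu$, then $\psi(\rho)\to(1+\sqrt\mu)^2$ in probability under both $\mathcal{H}_0$ and $\mathcal{H}_1$.
\end{proposition}
\begin{proof}
Each term of the sum is at most $a_i^TXa_i$, so $\psi(\rho)\le\lambdamax(\hat\Sigma)$. Let $\Pi$ be the projection on the $p=\lceil\epsilon n\rceil$ leading eigenvectors of $AA^T$. For $X=\Pi/p$, the $i$th term is at least $(\|\Pi a_i\|_2^2-\rho)/p$. Hence $\psi(\rho)\ge\lambda_p-\rho/\epsilon$, where $\lambda_p$ is the $p$th largest eigenvalue of $\hat\Sigma$. Under both hypotheses, the spectrum converges to the Marchenko--Pastur law, and $\lambdamax(\hat\Sigma)$ converges to its right edge $(1+\sqrt\mu)^2$ \citep{Baik06}. Letting $\epsilon\to0$ finishes the proof.
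\end{proof}

Our results leave two questions open. They do not cover the critical point $\theta=\theta^*$. They also do not decide whether a polynomial time test succeeds in the window $\theta^*<\theta<\sqrt\mu$, since we know of no efficient way to compute the test in Proposition~\ref{prop:above}. The low degree computations of \citet{Band20} suggest that no such test exists.

\end{document}
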